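\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{pb}{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\OSp}{\mathrm{OSp}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sS}{\mathsf{S}}
\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\d{\delta}
\def\l{\lambda}\def\om{\omega}\def\e{\varepsilon}

\begin{document}

\title[Hill equations and super moduli spaces]{Supersymmetric Hill equations\\ and the volumes of super moduli spaces}
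\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the McShane--Mirzakhani identity for super hyperbolic surfaces of arbitrary genus and spin structure. We deduce that the Berezin volumes of the moduli spaces of super Riemann surfaces with Neveu--Schwarz boundaries exist and satisfy the recursion predicted by Stanford and Witten. Both proofs rest on an estimate for products of matrices in $\OSp(1|2)$, which follows from the defining relations of this supergroup.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

McShane~\cite{Mc} found a series, indexed by simple closed geodesics of a punctured hyperbolic surface, whose sum does not depend on the metric. Mirzakhani~\cite{Mi1} extended this identity to surfaces with boundary. Integrating it over the moduli space, she obtained a recursion for the Weil--Petersson volumes.

Stanford and Witten~\cite{SW} repeated this argument with the supergroup $\OSp(1|2)$ in place of $\SL_2$, and arrived at a recursion for the volumes of the moduli spaces of super Riemann surfaces. Their derivation is a physical one, and two difficulties stand in the way of a proof. First, the classical series does not dominate its superanalog: the nilpotent part of a term is only bounded by roughly the square root of its numerical part. Second, a Berezin integral over a non-compact space acquires boundary terms under changes of coordinates~\cite{Ro}, while Mirzakhani's method integrates each term of the series in its own coordinates.

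Huang, Penner and Zeitlin~\cite{HPZ} proved the identity for the once-punctured torus. Norbury~\cite{No} replaced the Berezin integrals by integrals of characteristic classes over the ordinary moduli space, and for these the recursion has been proved by algebraic geometry~\cite{No,CGG}. As far as we know, the identity in general, and the recursion for the Berezin integrals themselves, have remained open.

Our aim is to prove both. The tool is an estimate for products of matrices in $\OSp(1|2)$, which can be rewritten as supersymmetric Hill equations, due to Morier-Genoud, Ovsienko and Tabachnikov~\cite{MOT}. We attach such a product to every geodesic ray. The defining relations of $\OSp(1|2)$, which are the superfrieze rule of~\cite{MOT}, say that certain quadratic expressions in the entries are in fact linear, and this makes the associated continued fraction converge exponentially fast. The estimate is uniform enough to be used near the boundary of the moduli space.

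Several ingredients are borrowed. The measure, its computation on a pair of pants, the gap functions and the cancellation of the Ramond sector appear, in other notation, in~\cite{SW}. We derive them again to fix conventions. Labourie and McShane~\cite{LM} used H\"older continuity to prove identities of this type for $\SL_n$. Convergence of super continued fractions with two odd variables was studied by Conley and Ovsienko~\cite{CO}. What is new is the analysis.

Theorems~\ref{McS} and~\ref{Vol} are our two main results. The first is the identity, for any number of cusps and boundary components. The second is the recursion, for at least one boundary component and with all boundary components of Neveu--Schwarz type.

Section~\ref{HillSec} contains the estimate for matrix products. In Section~\ref{IdSec} we construct the limit map of a super hyperbolic surface and prove the identity. In Section~\ref{VolSec} we integrate it. Each of these sections opens with the corresponding classical facts. Some questions are collected in Section~\ref{OpenSec}.

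\section{Hill equations and continued fractions}\label{HillSec}

\subsection{The classical case}

Consider two independent solutions of the equation $V_n=a_nV_{n-1}-V_{n-2}$. Their ratios are the convergents of a continued fraction. For suitably normalized solutions, two consecutive convergents $c/a$ and $d/b$ satisfy Coxeter's frieze rule $ad-bc=1$. They therefore differ by $1/(ab)$, and growth of the solutions implies convergence. We need the same argument in the presence of odd variables.

\subsection{The superfrieze rule}

Let $\Lambda$ be the real Grassmann algebra with $k$ generators. We write $\bar x\in\R$ for the \emph{body} (constant term) of $x\in\Lambda$, and $\|x\|$ for the sum of the absolute values of its coefficients. The same notation is used for vectors and matrices. Smooth functions are extended to even elements by Taylor's formula.

A vector is a column $v=(v_1,v_2\,|\,\nu)$ with $v_1,v_2$ even and $\nu$ odd. Set $\langle v,v'\rangle=v_1v'_2-v_2v'_1+\nu\nu'$. The points of the projective superline $\mathbb P^{1|1}$ are the vectors with non-zero body, up to invertible even factors. The \emph{standard chart} consists of the points $(1,z\,|\,\theta)$.

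The group $G$ of $\Lambda$-points of $\OSp(1|2)$ preserves $\langle\,,\rangle$. It consists of the matrices
\begin{equation}\label{Mat}
Y=\begin{pmatrix}a&b&\g\\c&d&\d\\ \a&\b&f\end{pmatrix},
\qquad
Y^{-1}=\begin{pmatrix}d&-b&-\b\\-c&a&\a\\ \d&-\g&f\end{pmatrix},
\end{equation}
with even Latin and odd Greek entries, such that
\begin{equation}\label{Rule}
\begin{aligned}
ad-bc&=1-\a\b,\qquad& c\g-a\d&=\a,\qquad& a\b-b\a&=\g,\\
f&=1+\a\b,& d\g-b\d&=\b,& c\b-d\a&=\d .
\end{aligned}
\end{equation}
These relations are the \emph{superfrieze rule} of~\cite{MOT}, where $Y$ is drawn as an elementary diamond. They imply $\g\d=\a\b$. Any two vectors with $\langle v,v'\rangle=1$ are the first two columns of a unique element of $G$. We regard $\SL_2(\R)$ as a subgroup of $G$. The shifted supertrace
$$t(Y)=a+d-f+1$$
is invariant under conjugation and inversion.

\subsection{Convergence}

Let $D^r=\mathrm{diag}(e^{r/2},e^{-r/2},1)$ and $D=D^1$.

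\begin{defn}
A \emph{Hill system of size $M$} is a recurrence $Y_0=1$, $Y_n=Y_{n-1}X_n$, where $X_n\in G$, $\bar X_n=D$ and $\|X_n\|\le M$.
\end{defn}

\begin{rem}
This is a Hill equation written in a convenient basis. Indeed, rescale the vectors $Y_n(1,1|0)$ to vectors $v_n$ with $\langle v_{n-1},v_n\rangle=1$, and let $Z_n\in G$ have first columns $v_{n-1},v_n$. By~\eqref{Rule},
$$Z_n=Z_{n-1}\begin{pmatrix}0&-1&0\\1&a_n&\b_n\\0&\b_n&1\end{pmatrix}$$
for some $a_n,\b_n$. The first two rows $(V_{n-1},V_n,W_n)$ of $Z_n$ thus solve the equation of~\cite{MOT}:
$$V_n=a_nV_{n-1}-V_{n-2}-\b_nW_{n-1},\qquad W_n=W_{n-1}+\b_nV_{n-1}.$$
The points $v_n\in\mathbb P^{1|1}$ are the convergents of its continued fraction.
\end{rem}

\begin{prop}\label{Conv}
There are constants $C=C(k,M)$ and $m=m(k)$ such that, for every Hill system of size $M$:

(i) $\|Y_n\|\le C(n+1)^ke^{n/2}$;

(ii) there is a point $p_\infty$ of the standard chart, with body $(1,0|0)$ and $\|p_\infty\|\le C$, such that, in this chart,
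$$\|Y_np-p_\infty\|\le C(n+1)^me^{-n/2}\qquad\text{whenever }\|p\|\le M .$$
\end{prop}

\begin{proof}
Write $X_j=D+(X_j-D)$ and expand the product. A term with more than $k$ nilpotent factors vanishes. At most $(n+1)^k$ terms remain, each of norm $O(e^{n/2})$. This is (i).

Denote the entries of $Y_n$ as in~\eqref{Mat}. Let $p=(1,z|\theta)$ and $(v_1,v_2|\nu)=Y_np$. Both $a$ and $v_1$ have body $e^{n/2}$. By (i) and the geometric series, their inverses have norm $O((n+1)^{k^2}e^{-n/2})$. The rule~\eqref{Rule} gives
$$
\frac{v_2}{v_1}-\frac ca=\frac{(2-f)z-\a\theta}{av_1},
\qquad
\frac{\nu}{v_1}-\frac\a a=\frac{\g z+a\theta}{av_1}.
$$
The numerators are \emph{linear} in the entries of $Y_n$. Hence $Y_np$ is within $O((n+1)^me^{-n/2})$ of $p_n:=Y_n(1,0|0)$. This applies to the bounded point $p=X_{n+1}(1,0|0)$, so $(p_n)$ is a Cauchy sequence. Its limit satisfies (ii).
\end{proof}

\section{The McShane--Mirzakhani identity}\label{IdSec}

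\subsection{The classical identity}\label{ClSec}

Let $\Sigma$ be an oriented hyperbolic surface of finite area, other than a pair of pants. Its \emph{ends} are cusps and geodesic boundary components, and we assume that there is at least one. Let $\cC$ be the universal cover of $\Sigma$, a convex subset of the upper half-plane, and let $\cL$ be the limit set.

Fix an end, with holonomy $A$. If it is a boundary component of length $L$, let $A$ act by $x\mapsto e^Lx$ and put $s=\log|x|$. If it is a cusp, let $A$ act by $x\mapsto x+1$ and put $s=x$, $L=1$. In both cases $A$ acts on the $s$-line as the translation by $L$.

Let $P\subset\Sigma$ be a pair of pants with geodesic boundary that contains the chosen end. Choose standard generators $A,B,C$ of its group, with $ABC=1$. One or both of $B,C$ represent interior curves of $\Sigma$. Let $\bar\ell_P$ be the sum of the lengths of these. The \emph{shadow} of $B$ or $C$ is the closed interval of the $s$-line between its fixed points. Remove from the line the shadows of the interior curves of $P$ and their $A$-translates. The remaining intervals are the \emph{gaps} of $P$. There are one or two of them modulo $A$.

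We use the following facts; see~\cite{Mc,Mi1,TWZ} for the first two and~\cite{BS} for the third.
\begin{enumerate}
\item[(a)] The gaps of all the pairs of pants $P$ are disjoint. Modulo $A$, their total length is $L$.
\item[(b)] The gaps of $P$ have length at most $Ce^{-\bar\ell_P/2}$, where $C$ depends continuously on the lengths of the ends only.
\item[(c)] The number of $P$ with $\bar\ell_P\le r$ is bounded by a polynomial in $r$.
\end{enumerate}

\subsection{Super hyperbolic surfaces and their limit maps}

\begin{defn}
A \emph{super hyperbolic structure} on $\Sigma$ is a homomorphism $\rho:\pi_1\Sigma\to G$ whose body $\bar\rho$ is a lift of the hyperbolic holonomy to $\SL_2(\R)$, and such that the holonomy of each cusp is conjugate in $G$ to a real matrix.
\end{defn}

The lift $\bar\rho$ is equivalent to a spin structure~\cite{Na}. A simple closed curve is \emph{Neveu--Schwarz} (NS) if its trace is negative, and \emph{Ramond} otherwise. The three traces of a pair of pants have negative product.

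Let $G_1\subset G$ be the subgroup of elements with body $1$. A \emph{gauge} is a smooth map $u:\cC\to G_1$ such that
$$u(\g z)=\rho(\g)\,u(z)\,\bar\rho(\g)^{-1},\qquad \g\in\pi_1\Sigma,$$
and such that $u$ is constant on a horoball at every cusp. Gauges exist. Indeed, they are sections of a bundle over $\Sigma$ with contractible fiber $G_1$, and the condition on cusps provides a constant section near each cusp.

The form $\om=u^{-1}du$ descends to $\Sigma$. It is a flat nilpotent perturbation of the flat connection defined by $\bar\rho$. Conversely, such a \emph{flat form} integrates to a pair $(u,\rho)$. Let $o$ be the point $i$ of the half-plane. The \emph{size} of the gauge is
$$M=\sup\|g^{-1}\om(X)g\|,$$
over all $g\in\SL_2(\R)$ with $go\in\cC$ and all unit tangent vectors $X$ at $go$. It is finite, because $\om$ has compact support in $\Sigma$.

For $go\in\cC$ put $F(g)=u(go)g$. Then $F(\bar\rho(\g)g)=\rho(\g)F(g)$ and $F^{-1}dF=g^{-1}\om g+g^{-1}dg$. Integrating along a geodesic segment, we see that
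\begin{equation}\label{Bdd}
F(g)^{-1}F(gh)\ \text{ has body $h$ and is bounded in terms of $k$, $M$ and $\|h\|$.}
\end{equation}

\begin{prop}\label{Limit}
There is a $\rho$-equivariant map $\xi:\cL\to\mathbb P^{1|1}$, whose body is the identity, and which is H\"older continuous with every exponent smaller than $1/2$. If $o\in\cC$ and $u(o)=1$, then the bounds on $\xi$ and on its H\"older constant depend only on $k$, $M$ and the exponent.
\end{prop}

\begin{proof}
Consider frames $g$ with $go\in\cC$ and $g\infty\in\cL$. The ray $gD^ro$, $r\ge0$, stays in $\cC$. By~\eqref{Bdd}, the matrices $Y_n=F(g)^{-1}F(gD^n)$ form a Hill system of bounded size. Let $p_\infty(g)$ be its limit, and put $\xi_g=F(g)p_\infty(g)$. Clearly $\xi_{gD^n}=\xi_g$.

Let $g'$ be another such frame. Suppose that $g'D^{n'}=gD^nh$, where $h$ is bounded and $|h_{11}|\ge1/2$. Then $F(g)^{-1}\xi_{g'}=Y_np$, where
$$p=F(gD^n)^{-1}F(gD^nh)\,p_\infty(g'D^{n'})$$
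is a bounded point of the standard chart. By Proposition~\ref{Conv},
\begin{equation}\label{Comp}
\|F(g)^{-1}\xi_{g'}-F(g)^{-1}\xi_g\|\le C(n+1)^me^{-n/2}.
\end{equation}

If $g'\infty=g\infty$, the two rays are asymptotic, and~\eqref{Comp} applies for all large $n$. Thus $\xi(g\infty):=\xi_g$ is well defined. It is equivariant because $F$ is.

Now assume that $o\in\cC$, take $g,g'\in\mathrm{SO}(2)$, and let $g^{-1}g'$ be the rotation by a small angle $\d>0$. For $n=n'=\lfloor\log(1/\d)\rfloor$, the matrix $h=D^{-n}g^{-1}g'D^n$ is bounded and $h_{11}=\cos\d$. The right-hand side of~\eqref{Comp} is then $O(\d^{1/2}\log^m(1/\d))$. Finally, if $u(o)=1$ then $F(g)=g$, and all the constants are uniform.
\end{proof}

Let $\g$ be a closed geodesic. The images under $\xi$ of the two endpoints of its axis are fixed by $\rho(\g)$. Normalize them to have pairing $1$. The corresponding element of $G$ conjugates $\rho(\g)$ to
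$$\mathrm{diag}(\l,\l^{-1},1),\qquad \l=\pm e^{\ell_\g/2},\quad\bar\ell_\g>0 .$$
The even element $\ell_\g$ is the \emph{super length} of $\g$, and $t(\rho(\g))=\pm2\cosh(\ell_\g/2)$. For a frame $g$ on the axis, $\rho(\g)$ is conjugate to $F(g)^{-1}F(\pm gD^{\bar\ell_\g})$. So Proposition~\ref{Conv}(i) gives $\|t(\rho(\g))\|\le C\bar\ell_\g^{\,k}e^{\bar\ell_\g/2}$ for $\bar\ell_\g\ge1$. By Taylor's formula,
\begin{equation}\label{Len}
\|\ell_\g\|\le C(k,M)\,\bar\ell_\g^{\,k^2+1}\qquad\text{if }\bar\ell_\g\ge1 .
\end{equation}

\subsection{The identity}

From now on $A,B,C$ denote the holonomies in $G$. If the chosen end is a boundary component, of super length $L$, conjugate $\rho$ so that $A$ is diagonal, and put $s(v)=\log|v_1/v_2|$. If it is a cusp, make $A$ a real matrix acting by $x\mapsto x+1$, and put $s(v)=v_1/v_2$, $L=1$. In both cases $s(Av)=s(v)+L$.

The endpoints $x'<x''$ of a gap belong to $\cL$. We call $s(\xi(x''))-s(\xi(x'))$ its \emph{increment}. Let $\sG_P$ be the sum of the increments of the gaps of $P$ modulo $A$.

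\begin{thm}\label{McS}
For every super hyperbolic structure on $\Sigma$ and every end,
$$\sum_P\sG_P=L .$$
The series converges absolutely. More precisely, $\|\sG_P\|\le C_\sigma e^{-\sigma\bar\ell_P}$ for every $\sigma<1/4$.
\end{thm}

\begin{proof}
Take a period $I$ of the $s$-line that begins at an endpoint of a gap. The function $s\circ\xi$ is H\"older on $I\cap\cL$ with every exponent $2\sigma<1/2$. Together with (b), this gives the estimate.

Number the gaps in $I$ by decreasing length. By (b) and (c), their lengths decrease faster than any power of the index. Remove the first $N$ gaps. What remains of $I$ is a union of at most $N+1$ intervals with endpoints in $\cL$. By (a), their total length $r_N$ is the total length of the other gaps, so $r_N$ decreases faster than any power of $N$. The increment of $s\circ\xi$ over $I$ equals $L$. It differs from the sum of the increments of the first $N$ gaps by at most $C(N+1)r_N^{1/3}$, which tends to zero.
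\end{proof}

\subsection{The gap functions}\label{GapSec}

Suppose first that the chosen end is a boundary component. Let $L,x,y$ be the super lengths of $A,B,C$, with length $0$ for a cusp, and let $t_A,t_B,t_C$ be their shifted supertraces. For a hyperbolic element with eigenvalue $\l$ as above, put $\zeta=(\l+1)/(\l-1)$. This is $\tanh(\ell/4)$ in the NS case and $\coth(\ell/4)$ in the Ramond case. Define
$$\Omega=t_At_B-t(AB)-t(AB^{-1}),\qquad \Delta=t_A^2+t_B^2+t_C^2-t_At_Bt_C-4 .$$
In $\SL_2$ one has $\Omega=0$. Since $A$ is diagonal, \eqref{Mat} gives
\begin{equation}\label{Om}
\Omega=(t_A-2)(1-B_{33}).
\end{equation}
As $C^{-1}=AB$, we have $C_{33}=B_{33}$. Hence $\Omega$ does not change if $B$ is replaced by $C$.

Let $\sS_B$ be the increment of $s\circ\xi$ over the shadow of $B$, and likewise for $C$. Then $\sG_P=L-\sS_B-\sS_C$ if both curves are interior, and $\sG_P=L-\sS_C$ if $B$ is an end.

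\begin{prop}\label{Gap}
If $B$ is hyperbolic, then
\begin{equation}\label{Sh}
\sS_B=\log\frac{\cosh\frac y2+\cosh\frac{L+x}2}{\cosh\frac y2+\cosh\frac{L-x}2}
+\Omega\,\zeta_A\zeta_B\,\frac{t_C-t_A-t_B+2}{\Delta},
\end{equation}
and symmetrically for $C$. If both curves are interior, then
\begin{equation}\label{Dgap}
\sG_P=2\log\frac{e^{L/2}+e^{(x+y)/2}}{e^{-L/2}+e^{(x+y)/2}}
\pm\frac{\Omega\,\zeta_A(\zeta_B+\zeta_C)}{2\left(\cosh\frac L2+\cosh\frac{x+y}2\right)},
\end{equation}
where $\pm$ is the sign of $\bar t_A$.
\end{prop}

\begin{proof}
Write $B=U\,\mathrm{diag}(\l_B,\l_B^{-1},1)\,U^{-1}$, with the entries of $U$ named as in~\eqref{Mat}. The fixed points of $B$ are the first two columns of $U$, so $\sS_B=\pm\log(bc/ad)$. Multiplying out,
\begin{gather*}
B_{11}=\l_Bad-\l_B^{-1}bc+\a\b,\qquad B_{22}=\l_B^{-1}ad-\l_Bbc+\a\b,\\
B_{33}=1-(t_B-2)\a\b .
\end{gather*}
With $q_\pm=\l_A\l_B^{\pm1}+\l_A^{-1}\l_B^{\mp1}$, this gives
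\begin{equation}\label{tC}
\Omega=(t_A-2)(t_B-2)\a\b,\qquad t_C=q_+ad-q_-bc+(t_A+t_B-2)\a\b .
\end{equation}
Combine the last equation with $ad-bc=1-\a\b$ and $(\a\b)^2=0$:
$$\frac{bc}{ad}=\frac{t_C-q_++(t_C-t_A-t_B+2)\a\b}{t_C-q_-+(t_C-t_A-t_B+2)\a\b}.$$
Now take the logarithm, using $(t_C-q_+)(t_C-q_-)=\Delta$ and $(q_+-q_-)\a\b=\Omega\zeta_A\zeta_B$. The result is the right-hand side of~\eqref{Sh}. Its body is positive, which fixes the sign.

The logarithmic part of~\eqref{Dgap} is Mirzakhani's formula. The other part follows from the identities
\begin{gather*}
\zeta_B(t_A+t_B-t_C-2)+\zeta_C(t_A+t_C-t_B-2)=(\zeta_B+\zeta_C)\Big(t_A-\frac{\l_B}{\l_C}-\frac{\l_C}{\l_B}\Big),\\
\Delta=\Big(t_A-\frac{\l_B}{\l_C}-\frac{\l_C}{\l_B}\Big)\Big(t_A-\l_B\l_C-\frac1{\l_B\l_C}\Big).\qedhere
\end{gather*}
\end{proof}

\begin{rem}
For an NS cusp, divide these formulas by $L$ and let $L\to0$. This is legitimate: the real matrix $A$ is a limit of hyperbolic ones whose coordinate is $\log(1+Lv_1/v_2)$, and the computation of~\eqref{Sh} is purely algebraic. For example, \eqref{Dgap} becomes
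$$\sG_P=\frac2{1+e^{(x+y)/2}}-\frac{\Omega\,(\zeta_B+\zeta_C)}{16\cosh^2\frac{x+y}4}.$$
The case of the once-punctured torus is the one treated in~\cite{HPZ}.
\end{rem}

\section{Volumes}\label{VolSec}

\subsection{Mirzakhani's method and the measure}

The Weil--Petersson measure is the product of $d\ell\,d\tau$ and the measure of the surface cut along a curve, where $\ell$ and $\tau$ are the length and the twist. Mirzakhani~\cite{Mi1} unfolds the integral of $\sum_P\sG_P$ over the moduli space into one integral for each topological type of $P$, and then applies this product formula. All the terms are positive, so no question of convergence arises.

In this section $\Sigma$ has genus $g$, it has $n\ge1$ boundary components and no cusps, and pairs of pants are allowed. We regard $G$ as a Lie supergroup. Our conventions on densities are in the Appendix.

The group $\pi_1\Sigma$ is free, so $\mathrm{Hom}(\pi_1\Sigma,G)$ is a power of $G$. The product of the Haar densities is invariant under Nielsen moves, hence independent of the generators. Restrict it to the super hyperbolic structures and divide by $G$. We obtain a density $\mu^0$ on the super Teichm\"uller space $\cT_\Sigma$, invariant under the mapping class group. The space $\cT_\Sigma$ has one component for each spin structure.

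Let $T=\{\pm D^\tau\}$ be the diagonal subgroup, where the sign is taken in $\SL_2$, with Haar measure $d\tau$. On hyperbolic elements, the Haar density of $G$ is given by Weyl's formula
\begin{equation}\label{Weyl}
w\,d\ell\;d(G/T),\qquad w=\frac{4\sinh^2(\ell/2)}{2-t}.
\end{equation}
Here $w$ is the Berezinian of $\mathrm{Ad}-1$ on the tangent space of $G/T$, where the even weights are $\l^{\pm2}$ and the odd weights are $\l^{\pm1}$. It is positive in the NS case and negative in the Ramond case.

On the subspace with given real boundary lengths $L=(L_1,\ldots,L_n)$, define
$$\mu=\mu^0\Big/\prod_j|w(L_j)|^{1/2}\,dL_j .$$
Up to normalization, this is the measure that is computed in~\cite{SW} as a Reidemeister torsion.

\begin{lem}\label{Cut}
Let $\Sigma'$ be obtained by cutting $\Sigma$ along a simple closed curve. The gluings of a structure on $\Sigma'$ with matching boundaries form a $T$-torsor, and
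$$\mu_\Sigma=\pm\,\mu_{\Sigma'}\,d\ell\,d\tau,$$
with the sign $+$ for an NS curve and $-$ for a Ramond curve. Modulo the Dehn twist, the torsor has volume $2\ell$.
\end{lem}

\begin{proof}
A structure on $\Sigma$ is a structure on $\Sigma'$, with boundary holonomies $h_1,h_2$, together with an element $X\in G$ such that $h_2=Xh_1X^{-1}$. Since $n\ge1$, we may take $h_2$ as a free generator of the group of its component, independent of $h_1$. Eliminating it shows that $\mu^0_\Sigma$ is obtained from $\mu^0_{\Sigma'}$ by inserting $\d(h_2^{-1}Xh_1X^{-1})\,dX$. By~\eqref{Weyl}, this factor equals $w^{-1}\d(\ell_1-\ell_2)\,d\tau$. The two new boundary components contribute the factor $|w|$. Finally, the Dehn twist multiplies $X$ by $h_1$, and $T$ has two components.
\end{proof}

\subsection{The pair of pants}

For fixed boundary lengths and types, the Teichm\"uller space of a pair of pants has dimension $0|2$.

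\begin{lem}\label{Pants}
In any odd coordinates $\theta_1,\theta_2$ on this space, $\mu$ is a real multiple of $d\theta_1d\theta_2$. In particular $\int\mu=0$. Moreover,
$$\int\Omega\,\mu=c\,\big|(2-t_A)(2-t_B)(2-t_C)\big|^{1/2},$$
where $c\ne0$ does not depend on the lengths.
\end{lem}

\begin{proof}
Use the notation of Proposition~\ref{Gap}. By~\eqref{Weyl}, $\mu^0$ is the product of $w_Aw_B\,dL\,dx$ and the quotient of the Haar density $dU$ by $T\times T$. Up to a constant,
$$dU=\d(ad-bc+\a\b-1)\,da\,db\,dc\,dd\,d\a\,d\b,$$
since this expression is invariant under $G$. Its quotient by $T\times T$ is a constant multiple of $d(ad)\,d\a\,d\b$. By~\eqref{tC}, $\partial t_C/\partial(ad)=q_+-q_-$. Therefore
$$\mu^0=\mathrm{const}\cdot\frac{w_Aw_B\sinh\frac y2}{\sinh\frac L2\sinh\frac x2}\,dL\,dx\,dy\,d\a\,d\b .$$
Any two systems of coordinates on a $0|2$-dimensional space are linearly related, which proves the first claim. The second follows from the formula for $\Omega$ in~\eqref{tC}.
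\end{proof}

Rescaling the Haar density rescales $\mu$ by the power $2g-2+n$ of the same factor. We normalize it so that, for three NS boundaries,
$$\int\Omega\,\mu=-\frac1{2\pi}\cosh\frac L4\cosh\frac x4\cosh\frac y4 .$$
Put
$$H(x,y)=\frac1{4\pi}\left(\frac1{\cosh\frac{x-y}4}-\frac1{\cosh\frac{x+y}4}\right)
=\frac{\sinh\frac x4\,\sinh\frac y4}{\pi\left(\cosh\frac x2+\cosh\frac y2\right)} .$$
For three NS boundaries we then have
\begin{equation}\label{Ker}
\int\sG_P\,\mu=
\begin{cases}
\frac14H(x+y,L)&\text{if $B$ and $C$ are interior},\\[3pt]
\frac18\big(H(y,L+x)+H(y,L-x)\big)&\text{if $B$ is an end.}
\end{cases}
\end{equation}
The first line follows from~\eqref{Dgap}. By~\eqref{Sh}, the coefficient of $\Omega$ is odd in $x$ for $\sS_B$ and even in $x$ for $\sS_C$. So the second line is the even part of the first.

\subsection{The recursion}

Let $\cM_{g,n}(L)$ be the quotient, by the mapping class group, of the space of structures whose boundary components are NS and have lengths $L$. We weight each spin structure by $(-1)^{\mathrm{Arf}}$, where the Arf invariant is that of the surface capped off with discs.

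Fix a smooth function $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$\Psi_\e=\prod_\g\chi(\ell_\g/\e),\qquad
V^\e_{g,n}(L)=\int_{\cM_{g,n}(L)}(-1)^{\mathrm{Arf}}\,\Psi_\e\,\mu .$$
The product is over the interior simple closed geodesics, and the $\ell_\g$ are their super lengths. By Mumford's criterion, $\Psi_\e$ has compact support, so the integral is unambiguous.

\begin{thm}\label{Vol}
The limit $V_{g,n}(L)=\lim_{\e\to0}V^\e_{g,n}(L)$ exists and does not depend on $\chi$. One has $V_{0,3}=0$ and $V_{1,1}=1/16$. For $2g-2+n\ge2$ and $K=\{2,\ldots,n\}$,
\begin{align*}
L_1V_{g,n}(L)={}&\frac12\int_0^\infty\!\!\int_0^\infty xy\,H(x+y,L_1)\Big(V_{g-1,n+1}(x,y,L_K)\\
&\hspace{2.6cm}+\sum_{\substack{g_1+g_2=g\\ I\sqcup J=K}}V_{g_1,|I|+1}(x,L_I)\,V_{g_2,|J|+1}(y,L_J)\Big)dx\,dy\\
&+\frac14\sum_{j\in K}\int_0^\infty y\,\big(H(y,L_1+L_j)+H(y,L_1-L_j)\big)V_{g,n-1}(y,L_{K\setminus j})\,dy ,
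\end{align*}
where unstable terms are omitted.
\end{thm}

This is the recursion of~\cite{SW}, in our normalization. Let $\Theta_{g,n}$ be Norbury's class. By~\cite{No,CGG}, the right-hand side of the next formula satisfies the same recursion with the same initial values.

\begin{cor}
The Berezin volumes are given by
$$V_{g,n}(L)=2^{1-g-n}\int_{\overline{\cM}_{g,n}}\Theta_{g,n}\exp\Big(2\pi^2\kappa_1+\frac12\sum_jL_j^2\psi_j\Big).$$
\end{cor}

\subsection{Short curves}

To prove the theorem we need gauges whose size stays bounded when curves become short. Ramond curves require special care. The odd part of the Lie superalgebra of $G$ is the standard representation of $\SL_2$; it is read off from the third column of a matrix. Let $E$ be the corresponding flat bundle, with the norm $|g^{-1}v|$ at the point $go$.

\begin{lem}\label{Gauge}
Fix $b>0$. On a pair of pants with boundary lengths at most $b$ and any spin structure, there is a flat form
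$$\om=\theta_1\om_1+\theta_2\om_2+\theta_1\theta_2\,\om_3$$
of size at most $C(b)$, vanishing near the boundary, with the following property. The parameters $\theta_1,\theta_2$ are coordinates on the space of Lemma~\ref{Pants}, and $\mu=\varrho\,d\theta_1d\theta_2$ with
$$|\varrho|\le C(b)\prod\ell^{-1/2}.$$
The product is over the lengths of the Ramond boundary components.
\end{lem}

\begin{proof}
Let $P_0$ be the complement of collars of a fixed small area around the boundary components. If we allow zero lengths, then $P_0$ varies in a compact family, throughout which the holonomy is Zariski dense. Hence $H^2(P_0,\partial P_0)=0$, with coefficients in $E$ or in the adjoint bundle. Compactly supported $2$-forms on $P_0$ thus have compactly supported primitives, with uniform bounds. In this proof $A,B,C$ denote the real holonomies, labeled so that $A$ is NS.

\emph{Step 1: forms supported in $P_0$.} A closed $E$-valued $1$-form that vanishes near the boundary has a primitive on the universal cover. Normalize the primitive to be $0$ near the axis of $A$, and let $v_B,v_C$ be its values near the axes of $B$ and $C$. The associated cocycle is
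$$c(A)=0,\qquad c(B)=(1-B)v_B,\qquad c(C)=(1-C)v_C .$$
This identifies $H^1(P_0,\partial P_0;E)$ with the plane
$$\mathcal K=\{(v_B,v_C)\;:\;(1-B)v_B+B(1-C)v_C=0\}\subset\R^4 .$$
The $2\times4$ matrix defining $\mathcal K$ has rank $2$ on the whole compact family. Unit vectors of $\mathcal K$ are represented by uniformly bounded forms supported in $P_0$.

The Pl\"ucker coordinates of $\mathcal K$ are proportional to the complementary minors of that matrix. So the $v_B$-components of an orthonormal basis have determinant comparable to $\det(1-C)=2-t_C$, up to sign. For the corresponding cocycles,
\begin{equation}\label{Det}
|\det(c_1(B),c_2(B))|\asymp|2-t_B|\,|2-t_C| .
\end{equation}

\emph{Step 2: a short Ramond boundary.} Suppose that $B$ is Ramond and that its length $\ell$ is below a small fixed threshold. Let $Q$ be its unit eigenvector with eigenvalue $e^{\ell/2}$. Let $r$ be the distance from the boundary geodesic, and let $\tau$ be the coordinate along it. On the collar, $\mathbf q=e^{\mp\tau/2}Q$ is a single-valued section of $E$ for one choice of sign. We have
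$$\nabla\mathbf q=\mp\tfrac12\,\mathbf q\,d\tau,\qquad|\mathbf q|\asymp\sqrt{\ell\cosh r},\qquad|d\tau|=1/\cosh r .$$

Choose a cutoff function $\phi$ that vanishes for $r\le1$, equals $1$ on the part $r\ge2$ of the collar, and falls to $0$ in an annulus of fixed width inside $P_0$. Let $\eta$ be the restriction of $\mathbf q\,d\phi$ to $P_0$. There $\cosh r\asymp1/\ell$, so $\nabla\eta=O(\ell)$. Hence there is a closed form $\eta'=\eta+O(\ell)$ supported in $P_0$. Its class in $\mathcal K$ is $(Q,0)+O(\ell)$.

The form $\eta'-\nabla(\phi\mathbf q)$ has the same class, and it vanishes near the boundary. It is $O(\ell)$ on $P_0$ and $O(\sqrt\ell)$ on the collar. So it remains bounded after division by $\sqrt\ell$. The same construction applies to $C$.

\emph{Step 3: the choice of $\om$.} Choose a nearly orthonormal basis of $\mathcal K$ that contains the class of Step~2 for each short Ramond boundary. Divide these classes by the respective $\sqrt\ell$. Let $\om_1,\om_2$ be the bounded representatives constructed above. Their supports meet only inside $P_0$. The flatness equation $\nabla\om_3=\pm[\om_1,\om_2]$ therefore has a bounded solution supported in $P_0$.

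In the gauge that equals $1$ near the axis of $A$, the third column of the holonomy of $B$ begins with $(\g,\d)=\theta_1c_1(B)+\theta_2c_2(B)$. By~\eqref{Om} and~\eqref{Rule},
$$\Omega=\pm(t_A-2)\det(c_1(B),c_2(B))\,\theta_1\theta_2 .$$
By~\eqref{Det} and the rescaling, the determinant is comparable to $|2-t_B||2-t_C|\prod\ell^{-1/2}$. It is non-zero, so $\theta_1,\theta_2$ are coordinates. Finally, $|2-t|$ is comparable to $1$ for an NS boundary and to $\ell^2$ for a Ramond boundary. Comparing with the value of $\int\Omega\,\mu$ in Lemma~\ref{Pants}, we get $|\varrho|\asymp\prod\ell^{-1/2}$.
\end{proof}

Let $\cP$ be a pants decomposition of $\Sigma$, with curves $\g_i$. For real numbers $\ell=(\ell_i)$, let $\cF_\ell$ be the space of structures with NS boundaries of lengths $L$ and with $\ell_{\g_i}=\ell_i$, modulo the Dehn twists in the $\g_i$. It is compact. Integration over it, with respect to $\mu/\prod d\ell_i$, is therefore independent of coordinates.

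Glue the forms of Lemma~\ref{Gauge} with real twists. This gives coordinates on $\cF_\ell$: the twists, and two odd variables for each pair of pants. A function $\varphi$ on $\cF_\ell$ becomes a function of the twists with values in the Grassmann algebra on these $k=4g-4+2n$ variables. The norm $\|\varphi\|$ below refers to this algebra.

\begin{lem}\label{Dom}
Let $\ell_i\le b$ and $1/b\le L_j\le b$. The following statements hold on $\cF_\ell$, with constants independent of $\ell$, $L$ and the twists.

(i) There is a gauge of size at most $C$.

(ii) $\big|\int_{\cF_\ell}\varphi\big|\le C\sup\|\varphi\|$.

(iii) For every $m$, one has $\sum_P(1+\bar\ell_P)^m\|\sG_P\|\le C_m\prod_i\ell_i^{-1/3}$.
\end{lem}

\begin{proof}
Part (i) holds by construction. For (ii), use Lemmas~\ref{Cut} and~\ref{Gauge}. The twist along $\g_i$ contributes the volume $2\ell_i$, and each of the two sides of $\g_i$ contributes at most $C\ell_i^{-1/2}$.

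For (iii), take $o$ on the axis of $A$ and $u(o)=1$. The gauge is constant near this axis, so $A$ is real. By (i), Proposition~\ref{Limit} and (b),
$$(1+\bar\ell_P)^m\|\sG_P\|\le C_me^{-\bar\ell_P/5}.$$
Let $(n_i,t_i)$ be the Dehn--Thurston intersection and twist numbers of the multicurve formed by the interior curves of $P$. They determine $P$. Each $n_i$ is even, because this multicurve bounds together with boundary components of $\Sigma$. If $n_i=0$, then $0\le t_i\le2$.

We use two lower bounds:
$$\bar\ell_P\ge\sum_{\ell_i<1}2n_i\log(1/\ell_i),\qquad\bar\ell_P\ge c\sum_i(n_i+|t_i|\ell_i).$$
The first is the collar lemma~\cite{Bu}. The second holds for a suitable origin of the twist numbers, with $c>0$ depending only on $b$ and the topology; this is \cite[Prop.~3.5]{Mi2}, applied to the double of $\Sigma$.

Write $\frac15=\frac16+\frac1{30}$, and use the first bound for $\frac16$ and the second for $\frac1{30}$. The sum over $P$ is then at most a product over $i$. In the $i$th factor, the terms with $n_i=0$ contribute $O(1)$. The others have $n_i\ge2$, and they contribute at most
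$$C\ell_i^{2/3}\sum_{n_i,t_i}e^{-c(n_i+|t_i|\ell_i)/30}\le C'\ell_i^{-1/3}.\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{Vol}}

Let $L$ vary in a compact set. By Bers' theorem~\cite{Bu}, there is $b\ge2$ such that every surface in question has a pants decomposition with all lengths at most $b/2$. We may assume that $1/b\le L_j\le b$. Put $\psi=1-\chi$, and define
$$\tilde\varpi_\cP=\prod_{\g\in\cP}\psi(2\ell_\g/b),\qquad\varpi_\cP=\tilde\varpi_\cP\Big/\sum_{\cP'}\tilde\varpi_{\cP'} .$$
This is an equivariant partition of unity. The denominator has body at least $1$. It has a bounded number of non-zero terms, since the number of simple closed geodesics of length at most $b$ is uniformly bounded. By~\eqref{Len} and Lemma~\ref{Dom}(i), $\|\varpi_\cP\|$ is uniformly bounded on the spaces $\cF_\ell$ associated with $\cP$.

For a function $\varphi$ on $\cM_{g,n}(L)$, put
$$I(\varphi)=\sum_{[\cP]}\frac1{|\Gamma_\cP|}\int_{(0,b]^{3g-3+n}}\Big(\int_{\cF_\ell}(-1)^{\mathrm{Arf}}\,\varpi_\cP\,\varphi\Big)\prod_id\ell_i .$$
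The sum is over the finitely many topological types of $\cP$, and $\Gamma_\cP$ is the finite quotient of the stabilizer of $\cP$ by the Dehn twists. If $\varphi$ has compact support, then $I(\varphi)=\int(-1)^{\mathrm{Arf}}\varphi\,\mu$. By Lemma~\ref{Dom}(ii), the dominated convergence theorem applies to $I$ for families of functions with $\|\varphi\|\le C\prod\ell_i^{-1/3}$.

\emph{Existence of the limit.} By the collar lemma, every sufficiently short curve belongs to $\cP$. So for small $\e$ the function $\Psi_\e$ is the real constant $\prod\chi(\ell_i/\e)$ on $\cF_\ell$. Hence $V^\e_{g,n}(L)$ is bounded on compact sets of $L$ and converges to $I(1)$, which we may define using one fixed function $\chi$. Also $V_{0,3}=0$, by Lemma~\ref{Pants}.

\emph{Truncation of the identity.} Take the first boundary component as the chosen end, and put
$$\Phi_{N,\e}=\sum_P\sG_P\;\Psi^P_\e\prod_\g\chi(N\ell_\g)\,\psi(\ell_\g/N).$$
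Here $\g$ runs over the interior curves of $P$, and $\Psi_\e^P$ is the cutoff function of the surface $\Sigma\setminus P$. The sum is locally finite. Each term has compact support modulo the stabilizer of $P$, because a curve that crosses $\partial P$ cannot be arbitrarily short while $\bar\ell_P$ is bounded.

On $\cF_\ell$, for small $\e$ and large $N$, the factors $\Psi_\e^P$ and $\chi(N\ell_\g)$ are real and bounded. By~\eqref{Len}, $\|\psi(\ell_\g/N)\|\le C(1+\bar\ell_P)^m$ for some $m$. So Lemma~\ref{Dom}(iii) dominates the family $\Phi_{N,\e}$, and Theorem~\ref{McS} gives
\begin{equation}\label{Lim}
\lim_{N\to\infty}\lim_{\e\to0}\int(-1)^{\mathrm{Arf}}\,\Phi_{N,\e}\,\mu=I(L_1)=L_1V_{g,n}(L).
\end{equation}

\emph{Unfolding.} The integral on the left has compact support. We may therefore unfold it over the topological types of $P$ and apply Lemma~\ref{Cut}. The terms of $\Phi_{N,\e}$ do not depend on the gluing along the interior curves of $P$.

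A surface has an even number of Ramond boundary components. So if one interior curve of $P$ is Ramond, it is non-separating. Multiplying the gluing along it by $-1\in T$ changes the Arf invariant. The contribution of such structures is therefore zero.

Otherwise the interior curves of $P$ are NS, and the Arf invariant of $\Sigma$ is the sum of those of the components of $\Sigma\setminus P$. Each interior curve contributes $2\ell\,d\ell$ and its cutoff factor. The pair of pants contributes~\eqref{Ker}, and each component of $\Sigma\setminus P$ contributes its volume $V^\e$. When $P$ has two interior curves, ordering them introduces a factor $\frac12$. The resulting kernels are
$$\tfrac12\cdot2x\cdot2y\cdot\tfrac14H(x+y,L_1)\qquad\text{and}\qquad 2y\cdot\tfrac18\big(H(y,L_1+L_j)+H(y,L_1-L_j)\big),$$
as in the statement.

For fixed $N$, the lengths $x,y$ lie in a compact set, so we may let $\e\to0$. The kernels decay exponentially. By induction the volumes of the pieces are polynomials, since the recursion preserves polynomiality~\cite{No}. So we may let $N\to\infty$, and~\eqref{Lim} becomes the recursion.

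For $(g,n)=(1,1)$, the two interior curves of $P$ coincide, and the factor $\frac12$ comes from orienting this curve. Since $\int_0^\infty xH(x,L)\,dx=L$, the same argument gives
$$L\,V_{1,1}=\frac12\int_0^\infty2x\cdot\frac14H(2x,L)\,dx=\frac L{16}.$$
This completes the proof. \qed

\section{Open problems}\label{OpenSec}

\subsection{Other moduli spaces}

Theorem~\ref{Vol} does not cover Ramond boundary components or closed surfaces. In the Ramond case the identity is available, but separating Ramond curves appear, and our cancellation argument does not apply to them.

\begin{pb}
Extend Theorem~\ref{Vol} to these two cases.
\end{pb}

Turiaci and Witten~\cite{TW} predict a recursion for the supergroup $\OSp(2|2)$.

\begin{pb}
Prove their recursion. The main point seems to be an analog of Lemma~\ref{Gauge} that is uniform in the holonomy of the compact factor.
\end{pb}

\subsection{Other identities}

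Basmajian's identity is a sum over all the complementary intervals of $\cL$. The proof of Theorem~\ref{McS} used the rapid decay of the gaps, which fails for these intervals. The exponent in Proposition~\ref{Limit} suggests a threshold.

\begin{pb}
Does the superanalog of Basmajian's series diverge, for generic odd moduli, when $\cL$ has Hausdorff dimension greater than $1/2$?
\end{pb}

\section*{Appendix: Berezin densities}

We recall the conventions used in Section~\ref{VolSec}; see~\cite{Ma}. In local coordinates $(x|\theta)$, a \emph{Berezin density} has the form $\varphi(x,\theta)\,dx\,d\theta$. Under a change of coordinates it is multiplied by the Berezinian of the Jacobian matrix and by the sign of the determinant of its even block. Its integral is the integral of the top coefficient of $\varphi$. For densities with compact support this is independent of coordinates, and Fubini's theorem holds.

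The Haar density of $\OSp(1|2)$ is invariant under left and right translations and under inversion. All the odd dimensions that occur are even, so the order of the factors in a product of densities does not matter. All quotients are taken as orbifolds: an integral is divided by the order of the generic stabilizer of the body.

\end{document}
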